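\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\R{\mathbb R}
\def\K{\mathbb K}
\def\E{\mathcal E}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\V{\mathcal V}
\def\eps{\varepsilon}
\def\dive{\operatorname{div}}

\title{The Cahn--Hilliard equation with weak random sources:
algebraic coarsening and complete phase separation in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds on the speed of coarsening are proved for the Cahn--Hilliard equation in two and three dimensions, with regular or logarithmic potential. The equation contains a random source whose amplitude $\sigma$ enters the rates only through $|\log\sigma|$. The initial datum is any state of bounded energy density. In every smooth container, the truncated mean square curvature of the interfaces decays in time average like a negative power of time, uniformly in the volume. This holds for Neumann conditions and for dynamic boundary conditions of Cahn--Hilliard type, including the forward-backward one. In a uniformly convex container of size $L$ with Neumann conditions, the free energy falls to the order $L^{d-1}$ of its minimum within a time $CL^{d+16}|\log\sigma|^4$, with probability at least $1-\sigma$. The exponents are not expected to be sharp.

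\vspace{2mm}
\noindent\textbf{AMS (MOS) subject classification:} 35K35, 35K61, 35B40, 35R60, 74N20, 82C26.
\end{abstract}

\section{Introduction}

The subject of this paper is the Cahn--Hilliard system
\begin{align}
\partial_tu-\Delta\mu=0\qquad&\text{in }\Omega\times(0,\infty),\label{CH1}\\
\mu=-\Delta u+F'(u)-f\qquad&\text{in }\Omega\times(0,\infty),\label{CH2}
\end{align}
with initial condition $u(0)=u_0$. The unit of length is the thickness of the interfaces, so the container is large: $\Omega=L\Omega_1$, where $\Omega_1\subset\R^d$ ($d=2$ or $3$) is a fixed bounded smooth domain and $L\ge1$. On $\Gamma=\partial\Omega$ we prescribe either the Neumann conditions
\begin{equation}
\partial_\nu\mu=\partial_\nu u=0,\tag{N}
\end{equation}
or, for some $\delta\in[0,1]$, the dynamic conditions
\begin{equation}
\partial_tu+\partial_\nu\mu-\Delta_\Gamma\mu=0,\qquad
\mu=\partial_\nu u-\delta\Delta_\Gamma u+F_\Gamma'(u)-f.\tag{D}
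\end{equation}
The main examples for the double-well potential $F$ are
\[
F_{\rm reg}(r)=\tfrac14(r^2-1)^2,\qquad
F_{\rm log}(r)=(1+r)\ln(1+r)+(1-r)\ln(1-r)-\theta_0r^2+\text{const},
\]
with $\theta_0>1$. Conditions (D) were studied for $\delta>0$ in \cite{GMS,CF}. Colli, Fukao and Scarpa \cite{CFS} proved well-posedness for $\delta=0$, when the boundary equation is of forward-backward type, and they stress that \eqref{CH1}--\eqref{CH2} is itself a regularized forward-backward equation. We take their solutions as given and ask where the backward instability leads. Does the mixture actually separate, and how long does this take?

The expected picture is classical. A fine mixture of the two phases forms and then coarsens, with a length scale of order $t^{1/3}$ \cite{LiSl}. The process should end at a time of order $L^3$, when the free energy has dropped from order $L^d$ to order $L^{d-1}$. The initial stage is analysed in \cite{MW}. Kohn and Otto \cite{KO} proved that, in time average, coarsening is not \emph{faster} than predicted. As they observe, no converse can hold for all solutions, because there are unstable equilibria with fine structure. Slow transients are also seen numerically \cite{GNRW}, and in one dimension the layers move exponentially slowly \cite{ABF}. Theorems on convergence to equilibrium, such as \cite{AW,FW}, neither identify the limit nor bound the time needed to approach it in terms of $L$. We know of no published algebraic lower bound on coarsening for general data, with or without noise.

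We prove two such bounds when $f$ is random and as small as one likes. Theorem~\ref{thm:alg} gives algebraic decay of the curvature of the interfaces. It is uniform in the volume and in $\delta\in[0,1]$. Theorem~\ref{thm:poly} shows that, under (N), phase separation in a uniformly convex container is completed in a time polynomial in $L$, even if $|f|\le e^{-L}$. Thus a curved wall and a trace of noise leave no room for exponentially long-lived states with many interfaces. Both results cover $F_{\rm log}$ in three dimensions, where strict separation from the pure phases is not known in general. We do not reach the conjectured exponents $1/3$ and $3$, and we do not treat random initial data with $f=0$.

The proofs build on known ideas. From the work of Jin, Ge, Netrapalli, Kakade and Jordan \cite{Jin} on perturbed gradient descent in $\R^n$ we borrow the observation that, of two trajectories separated along an unstable direction, at most one can stay near a saddle. Their theorem requires a Lipschitz gradient and Hessian, and its bound grows with the total energy. We need a version which is local in space and allows a singular potential. We combine it with a quantitative instability result for all approximate equilibria of large energy. The latter uses the identity of Casten--Holland and Matano \cite{CaHo,Ma}, its refinement by Sternberg and Zumbrun \cite{SZ}, who proved connectedness of stable interfaces in strictly convex domains, Modica's function \cite{Mo85}, and conformal test fields in the spirit of Lawson and Simons \cite{LS}.

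Section~\ref{sec:main} contains the assumptions and the statements. In Section~\ref{sec:proof} we derive uniform estimates, study the solution where it dissipates little, and show that it leaves unstable states. Then we prove the two theorems. Three linear lemmas are collected in the Appendix.

\section{Setting and main results}\label{sec:main}

We suppose $0\in\Omega_1$ and make the following assumptions.
\begin{description}
\item[A1] There are $0<r_s<r_*<r_0\le\infty$ such that $F\in C^3(-r_0,r_0)$ is nonnegative and vanishes exactly at $\pm r_*$, with $F''<0$ for $|r|<r_s$ and $F''>0$ for $|r|>r_s$. Moreover, $F'(r)\to\pm\infty$ as $r\to\pm r_0$. If $r_0=\infty$, then $\liminf_{|r|\to\infty}F''(r)/r^2>0$. If $r_0<\infty$, we extend $F$ by its limits at $\pm r_0$ and by $+\infty$ beyond.

\item[A2] In case (D), $F_\Gamma\ge0$, $F=\widehat\beta+\widehat\pi$ and $F_\Gamma=\widehat\beta_\Gamma+\widehat\pi_\Gamma$. Here $\widehat\pi,\widehat\pi_\Gamma$ have Lipschitz derivatives, while $\widehat\beta,\widehat\beta_\Gamma:\R\to[0,\infty]$ are convex, lower semicontinuous and vanish at $0$. Their subdifferentials satisfy $D(\beta_\Gamma)\subseteq D(\beta)$, and the minimal sections satisfy $|\beta^\circ|\le C(1+|\beta_\Gamma^\circ|)$ on $D(\beta_\Gamma)$.

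\item[A3] For some $\sigma\in(0,1/2]$,
\[
f(x,t)=\sigma\sum_{k\ge0}\vartheta(t-k)\sum_{n\ge0}4^{-n}\sum_{j\in\mathbb Z^d}\xi_{k,n,j}\,\chi(2^nx-j).
\]
The $\xi_{k,n,j}$ are independent and uniformly distributed on $[-1,1]$. The functions $\vartheta\in C_c^\infty(0,1)$ and $\chi\in C_c^\infty(\R^d)$ are nonnegative, with $\int\vartheta=1$ and $\sum_j\chi(\cdot-j)=1$.
\end{description}
Thus $f$ has a finite range of dependence, and $|f|+|\nabla f|+|\partial_tf|\le C\sigma$ for every realization.

\subsection{Variational setting}
In case (D), let $\V$ be the space of functions in $H^1(\Omega)$ with trace in $H^1(\Gamma)$, and set
\begin{gather*}
(v,w)_H=\int_\Omega vw+\int_\Gamma vw,\qquad
a(v,w)=\int_\Omega\nabla v\cdot\nabla w+\int_\Gamma\nabla_\Gamma v\cdot\nabla_\Gamma w,\\
\E(v)=\int_\Omega\Big(\frac12|\nabla v|^2+F(v)\Big)+\int_\Gamma\Big(\frac\delta2|\nabla_\Gamma v|^2+F_\Gamma(v)\Big).
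\end{gather*}
In case (N), let $\V=H^1(\Omega)$ and omit the integrals over $\Gamma$. For $w\in\V^*$ with $\langle w,1\rangle=0$ we put $\|w\|_*=\sup\{\langle w,v\rangle:a(v,v)\le1\}$, the duality being induced by $(\cdot,\cdot)_H$. A norm without subscript is the $L^2$ norm in the bulk. Our last assumption concerns the initial datum.
\begin{description}
\item[A4] $u_0\in\V$ and $\E(u_0)\le E_0L^d$. The mean $m=(u_0,1)_H/(1,1)_H$ lies in $(-r_0,r_0)$ and, in case (D), in $\operatorname{Int}D(\beta_\Gamma)$.
\end{description}
The constants $C,c>0$ may depend on $\Omega_1$, $F$, $F_\Gamma$, $\vartheta$, $\chi$, $E_0$, but never on $L$, $\sigma$, $\delta$ or the time horizon. The domains $L\Omega_1$ are uniformly smooth at unit scale, so Sobolev, trace and local regularity estimates hold with such constants.

\subsection{Concept of solution}
For every realization of $f$ there is a unique global weak solution. This is classical for (N), see \cite{KNP,Mi}. For (D) it is \cite[Thms.~2.7--2.8]{CFS}, where the second condition in (D) is read as a subdifferential inclusion. We use only the following properties.

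For every $T>0$ we have $u\in H^1(0,T;\V^*)\cap L^\infty(0,T;H^1(\Omega))$, $\mu\in L^2(0,T;\V)$ and $\Delta u,F'(u)\in L^2(\Omega\times(0,T))$. Equation \eqref{CH2} holds almost everywhere, $\partial_\nu u=0$ in case (N), and $\langle\partial_tu,v\rangle+a(\mu,v)=0$ for all $v\in\V$. The energy inequality
\begin{equation}\label{energy}
\E(u(t))+\frac12\int_s^ta(\mu,\mu)\le\E(u(s))+\frac12\int_s^ta(f,f)
\end{equation}
holds for $s=0$, and in case (N) for all $s\le t$. It comes from the chain rule $\frac d{dt}\E(u)=-a(\mu,\mu+f)$, and for $\delta=0$ from lower semicontinuity in the limit $\delta\searrow0$ of \cite[Thm.~2.8]{CFS}. Finally, let $w=u-u'$ be the difference of two solutions with the same mean and with sources $f,f'$. By monotonicity, as in \cite[\S3.3]{CFS},
\begin{equation}\label{diff}
\frac12\frac d{dt}\|w\|_*^2+\|\nabla w\|^2\le C\|w\|_H^2+\|f-f'\|_H^2 .
\end{equation}

\subsection{Main results}
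For a state $U$ we introduce the second variation and the curvature density
\[
Q_U(v)=\int_\Omega\big(|\nabla v|^2+F''(U)v^2\big),\qquad
\A(U)^2=|D^2U|^2-\big|\nabla|\nabla U|\big|^2.
\]
Where $\nabla U\ne0$ one has $\A(U)^2=|\nabla U|^2|\nabla\mathbf n|^2$ with $\mathbf n=\nabla U/|\nabla U|$. So $\A(U)^2$ controls the squared curvature of the level sets, weighted by the diffuse surface measure $|\nabla U|^2dx$. We call $U$ \emph{$\ell$-stable at $x$} if $B_\ell(x)\subset\Omega$ and $Q_U(v)\ge-\ell^{-2}\|v\|^2$ for all $v\in H^1_0(B_\ell(x))$ with $\int v=0$.

\begin{thm}\label{thm:alg}
Assume {\bf A1--A4}, with {\rm(N)} or {\rm(D)}. Let $1\le T\le\sigma^{-2}$ and
\[
\ell=\min\bigg\{\Big(\frac T{|\log\sigma|^9}\Big)^{1/37},\ \Big(\frac L{|\log\sigma|}\Big)^{1/5}\bigg\}.
\]
Then
\[
\mathbb E\,\frac1{T|\Omega|}\int_0^T\!\!\int_\Omega
\Big(\mathbf 1_{\{u(t)\text{ is not $\ell$-stable at }x\}}+\min\{1,\A(u)^2\}\Big)\,dx\,dt\le\frac C\ell .
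\]
\end{thm}

\begin{remark}
The first term excludes unmixed states in the spinodal region. The second one measures coarsening: for an array of droplets or a sponge with length scale $r$, its average is of order $r^{-3}$. The bound is a negative power of $T$, uniformly in $L\ge T$, even for $\sigma=\exp(-T^{1/10})$. It leaves room for stacks of flat layers, which the next theorem removes.
\end{remark}

We call $\Omega_1$ \emph{uniformly convex} if the principal curvatures of its boundary are positive.

\begin{thm}\label{thm:poly}
Assume {\bf A1}, {\bf A3}, {\bf A4} and {\rm(N)}. Let $\Omega_1$ be uniformly convex and let $F''(m)<0$. There are constants $C$ and $L_0$, depending also on $m$, with the following property. If $L\ge L_0$ and $0<\sigma\le L^{-11}$, then with probability at least $1-\sigma$
\[
\E(u(t))\le CL^{d-1}\qquad\text{for all }t\text{ with }\ CL^{d+16}|\log\sigma|^4\le t\le\frac1{\sigma^2L}.
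\]
\end{thm}

\begin{remark}
The minimum of $\E$ at mean $m$ is of order $L^{d-1}$ \cite{Mo87}, so the energy bound is optimal up to the constant. If the source is switched off within the above time interval, the bound persists forever by \eqref{energy}. Both theorems fail for $f=0$, as $u\equiv m$ shows. For general gradient dynamics, random initial data cannot replace the noise \cite{Du}.
\end{remark}

\section{Proofs}\label{sec:proof}

\subsection{Uniform estimates}
\noindent{\bf First estimate.} By \eqref{energy} and {\bf A3--A4}, and since $\|\partial_tu\|_*^2=a(\mu,\mu)$,
\begin{equation}\label{est1}
\E(u(t))+\int_0^t\big(\|\nabla\mu\|^2+\|\partial_tu\|_*^2\big)\le CL^d\qquad\text{for }t\le3\sigma^{-2}.
\end{equation}

\noindent{\bf Second estimate.} Inequality \eqref{diff} and Lemma~\ref{lem:ehr} give
\begin{equation}\label{est2}
\frac d{dt}\|w\|_*^2+\|w\|_{H^1(\Omega)}^2\le C\|w\|_*^2+C\|f-f'\|_H^2.
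\end{equation}
In particular, $u$ depends measurably on the $\xi_{k,n,j}$, and $u(t)$ depends only on those with $k<t$.

\smallskip
\noindent{\bf Third estimate.} Apply \eqref{est2} to the difference quotients of $u$ in time, multiply by $\min\{t,1\}$, integrate and use \eqref{est1}. For every realization we obtain
\begin{equation}\label{est3}
\int_1^{2\sigma^{-2}}\!\!\int_\Omega\D\le CL^d,\qquad\text{where }\ \D=|\nabla\mu|^2+|\partial_tu|^2+|\nabla\partial_tu|^2.
\end{equation}

\subsection{Regularity where the dissipation is small}
We treat two configurations together.
\begin{itemize}
\item \emph{Interior:} the boundary condition is (N) or (D), and $R\ge20$. For $i=1,2,3$, $K_i$ is the cube with centre $x_0$ and side $(7+i)R$, and $K_3\subset\Omega$.
\item \emph{Global:} the hypotheses of Theorem~\ref{thm:poly} on $\Omega_1$, $m$ and the boundary condition hold. Here $R=L$ and $K_1=K_2=K_3=\Omega$.
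\end{itemize}
Balls and neighbourhoods are tacitly intersected with $\Omega$. Put $b(t)^2=\int_{K_3}\D(\cdot,t)$. Since $\Delta\mu=\partial_tu$, local $H^2$ estimates give, for a.e.\ $t\ge1$,
\begin{equation}\label{osc}
\operatorname*{osc}_{B_4(x)}\mu(t)\le Cb(t)\qquad\text{for all }x\in K_2.
\end{equation}

\begin{lem}\label{lem:snap}
There are constants $r_1<r_0$ and $C_1$ such that the following holds for a.e.\ $t\ge1$ with $Rb(t)\le1$. The function $U=u(t)$ lies in $H^3(K_2)$ and satisfies $\sup_{K_2}|U|<r_0$. Moreover, either $|U|\ge r_*$ on $K_2$, or
\begin{equation}\label{bounds}
|U|\le r_1,\qquad|\nabla U|\le C_1\qquad\text{on }K_2.
\end{equation}
In the global configuration, \eqref{bounds} holds and $|\mu+f|\le C_1$.
\end{lem}

\begin{proof}
Let $g=(\mu+f)(t)$. By \eqref{osc}, its oscillation on the $4$-neighbourhood of $K_2$ is at most $C$. Suprema and infima of $g$ refer to this set. Fix a small $c_*>0$. If $A$ and then $C_*$ are large, the function $h=A|x-y|^2/(1-|x-y|^2)$ satisfies $\Delta h\le C_*+c_*h^3$ in $B_1(y)$. Suppose that $k\in[-r_*,r_0)$ and
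\begin{equation}\label{level}
F'(r)\ge\sup g+C_*+c_*(r-k)^3\qquad\text{for all }r\in[k,r_0).
\end{equation}
In the interior configuration, let $y$ be within distance $2$ of $K_2$. Then $(U-k-h)_+$ is subharmonic and compactly supported in $B_1(y)$, so $U(y)\le k$. In the global configuration, testing \eqref{CH2} by $(U-k)_+$ gives $U\le k$.

By {\bf A1}, for $c_*$ small, \eqref{level} holds with some $k<r_0$ depending only on an upper bound for $\sup g$. It holds with $k=-r_*$ if $\sup g\le-C$. The lower bounds are symmetric. Thus $|U|\ge r_*$ if $\sup g\le-C$ or $\inf g\ge C$, which is impossible in the global configuration because $|m|<r_s$. Otherwise $|g|\le C$ and $|U|\le r_1$. Elliptic regularity gives the remaining assertions.
\end{proof}

\begin{lem}\label{lem:traj}
There are constants $r_2<r_0$ and $\rho_0>0$ with the following property. Let $t_0,\tau\ge1$ and $\rho\le\rho_0$. Suppose that $U=u(t_0)$ satisfies \eqref{bounds} and
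\begin{equation}\label{quiet}
\tau\int_{t_0}^{t_0+\tau}b^2\le\rho^2.
\end{equation}
Then $\|u(t)-U\|_{H^1(K_3)}\le\rho$, and $|u(t)|\le r_2$ on $K_1$, for all $t\in[t_0,t_0+\tau]$.
\end{lem}

\begin{proof}
The first claim follows from the Schwarz inequality. Fix $k_0\in(r_1,r_0)$, a point $x\in K_1$ and a cutoff $\zeta$ of $B_1(x)$ in $B_2(x)$. For $\rho_0$ small, $v=\zeta(k_0-u)_+$ satisfies $\|v\|_{H^1}\le C$ and $\int v\ge c$. Since $F'$ is bounded above on $(-r_0,k_0]$, testing \eqref{CH2} by $v$ gives $\int(\mu+f)v\le C$. With \eqref{osc} we get $\mu+f\le C'+Cb$ on $B_2(x)$.

Choose $k_1\in[k_0,r_0)$ with $F'\ge C'$ on $[k_1,r_0)$. By Kato's inequality, $y=(u-k_1)_+$ is a weak subsolution of
\[
\partial_ty-\Delta y\le|\partial_tu|+Cb\quad\text{in }B_2(x)\times(t_0,t_0+\tau),\qquad y(t_0)=0,
\]
with the Neumann condition on $\Gamma$ in the global configuration. The right-hand side has norm at most $C\rho$ in $L^2_tL^6_x$, and $\|y(t)\|_{L^2(B_2(x))}\le\rho$. As $\frac12+\frac d{12}<1$, the local maximum principle \cite[Ch.~III, \S8]{LSU} on unit cylinders gives $y\le C\rho$ on $B_1(x)$; near $\Gamma$ it is applied after reflection. For $\rho_0$ small, $k_1+C\rho_0<r_0$. The lower bound is symmetric.
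\end{proof}

\subsection{Escape from unstable states}
Fix $\gamma\in(0,1]$; in this subsection the constants may depend on $\gamma$. Let $\ell\ge1$, with $\ell=L$ in the global configuration. For constants $M,M',c_0$ to be chosen, set
\begin{equation}\label{par}
\tau=M\ell^4|\log\sigma|,\qquad
\begin{cases}\rho=c_0\tau^{-2},\quad R=M'\tau&\text{(interior)},\\ \rho=c_0\tau^{-1}&\text{(global)}.\end{cases}
\end{equation}
Let $S(t_0)$ be the event that \eqref{quiet} holds, that $U=u(t_0)$ satisfies \eqref{bounds}, and that
\begin{equation}\label{unst}
Q_U(v)<-\gamma\ell^{-2}\|v\|^2\quad\text{for some }v\text{ with }\textstyle\int v=0.
\end{equation}
Here $v\in H^1_0(B_\ell(x_0))$ in the interior configuration, and $v\in H^1(\Omega)$ in the global one.

\begin{prop}\label{prop:esc}
The constants $M,M',c_0$ can be chosen so that $\mathbb P(S(t_0))\le\sigma^2$ whenever $t_0\ge1$ and $\tau\le\sigma^{-2}$.
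\end{prop}

\begin{proof}
We choose $M$ last, and no other constant depends on it. Let $k=\lceil t_0\rceil$. The variables $\xi_{k',n,j}$ with $k'<k$ determine $U$. We fix them, and we may assume that \eqref{bounds} and \eqref{unst} hold.

Let $\K=\Omega$ in the global configuration. In the interior one, let $\K$ be the torus obtained by identifying opposite faces of $K_1$. We use the notation introduced before Lemma~\ref{lem:grow}, with $V_0=F''(U)$. By the Poincar\'e inequality, $\|v\|_{-1}\le C\ell\|v\|$. Hence, after normalization,
\[
\|v\|_{-1}=1,\qquad Q(v)\le-2\lambda,\qquad\lambda=c\ell^{-4}\le1.
\]
Note that $\lambda\tau=cM|\log\sigma|$. Put $\eta=1$ in the global configuration and $\eta=\lambda$ in the interior one.

\smallskip
\noindent{\bf Step 1: a source that excites the instability.}
We first find $\psi_0$ with $\|\nabla\psi_0\|\le2$ and $[\psi_0]^2\ge c\eta$. In the global configuration, take the mean-zero solution of the Neumann problem $-\Delta\psi_0=\phi_1$.

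In the interior configuration, \eqref{gard} gives $\|v\|\le C$. Also $2\lambda\le-Q(v)\le C\|\Pi v\|_{-1}^2+\lambda$, so $\|\Pi v\|_{-1}^2\ge c\lambda$. Since $\int v=0$, the Newtonian potential $\psi_1$ of $v$ satisfies
\[
|\psi_1(x)|+|x-x_0||\nabla\psi_1(x)|\le C\ell^{1+d/2}|x-x_0|^{1-d}\qquad\text{for }|x-x_0|\ge2\ell.
\]
Let $\psi_0$ be $\psi_1$ times a standard cutoff of $B_{R/4}(x_0)$ in $B_{R/2}(x_0)$. Then
\[
\|\Delta\psi_0+v\|_{-1}\le CR\|\Delta\psi_0+v\|\le C\ell(\ell/R)^{d/2}\le C\sqrt\lambda/M,
\]
so $\psi_0$ is as required for $M$ large.

Next choose $n$ with $\tau\le2^n<2\tau$. Let $c_j$ be the mean of $\psi_0$ over the ball with centre $2^{-n}j$ and radius $2^{-n}$, after extending $\psi_0$ to $\R^d$ with comparable Dirichlet norm (by zero in the interior configuration). The quasi-interpolant $\psi=\sum_jc_j\chi(2^n\cdot-j)$ satisfies $\|\nabla\psi\|\le C$ and $\|\psi-\psi_0\|\le C/\tau$, by local Poincar\'e inequalities. Hence $[\psi-\psi_0]\le C/\tau\le C\sqrt\eta/M$. After dividing by a constant, we have
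\[
\psi=\sum_{j\in\mathcal J}c_j\chi(2^n\cdot-j),\qquad\|\nabla\psi\|\le1,\qquad[\psi]^2\ge c\eta,\qquad\#\mathcal J+\max|c_j|\le\tau^C.
\]
In the interior configuration, $\psi$ is supported in $B_R(x_0)$.

\smallskip
\noindent{\bf Step 2: two trajectories.}
Suppose that two realizations belong to $S(t_0)$ and differ only by
\begin{equation}\label{line}
\xi_{k,n,j}-\xi'_{k,n,j}=s\,4^nc_j/\sigma,\qquad j\in\mathcal J,
\end{equation}
with $s\ne0$. Then $f-f'=s\vartheta(t-k)\psi$, and $\widehat w(t)=(u-u')(k+t)/s$ solves
\begin{equation}\label{lin}
\partial_tw=\Delta(-\Delta w+Vw-\vartheta\psi),\qquad w(0)=0,
\end{equation}
in $K_1\times(0,\tau-1)$. Here $V=\int_0^1F''(u'+\theta(u-u'))\,d\theta$ is evaluated at time $k+t$. By Lemma~\ref{lem:traj},
\[
|V|\le C,\qquad\|V(t)-V_0\|_{L^2(K_1)}\le C\rho,\qquad\|\widehat w(t)\|_{L^2(K_1)}\le2\rho/|s|.
\]
Let $w$ solve \eqref{lin} on $\K$. For $M$ large we have $\rho\tau\le c_0\eta$, so Lemma~\ref{lem:grow} applies if $c_0$ is small. With the Poincar\'e inequality on $\K$, it gives
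\begin{equation}\label{lower}
\|w(\tau-1)\|\ge\tau^{-C}e^{\lambda\tau/2}.
\end{equation}

In the global configuration $w=\widehat w$. In the interior one, the squared space-time $L^2$ norms of $\widehat w$ and $w$ are at most $CR^2e^{C\tau}$, by \eqref{est2} and its analogue on $\K$. Apply Lemma~\ref{lem:cone} to $w-\widehat w$ at the points of $B_{2R}(x_0)$, and to $w$ at the other points of $\K$. This yields
\[
\|w(\tau-1)\|^2\le C\|\widehat w(\tau-1)\|^2_{L^2(K_1)}+CR^{d+2}e^{C\tau-R},
\]
and the last term is at most $1$ for $M'$ large. In both configurations, therefore, $\|w(\tau-1)\|\le C/|s|+1$. We compare with \eqref{lower} and use $\tau\le\sigma^{-2}$. For $M$ large this gives $|s|\le\sigma^{cM-C}$.

\smallskip
\noindent{\bf Step 3: the probability.}
Fix all the variables except $\xi_{k,n,j}$, $j\in\mathcal J$. By Step~2, the corresponding section of $S(t_0)$ meets each line of direction \eqref{line} in a set of length at most $\sigma^{cM-C}$. The orthogonal projection of $[-1,1]^N$ on a hyperplane has area at most $2^{N-1}\sqrt N$. By Fubini's theorem, $\mathbb P(S(t_0))\le\sqrt{\#\mathcal J}\,\sigma^{cM-C}\le\sigma^2$ for $M$ large.
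\end{proof}

\subsection{Algebraic coarsening}
Here we prove Theorem~\ref{thm:alg}. We need two identities from \cite{CaHo,Ma,SZ}. Let $U\in H^3$ solve $-\Delta U+F'(U)=g$ with $\sup|U|<r_0$, and let $\zeta$ be Lipschitz. Assume that $\zeta$ has compact support, or that $\partial_\nu U=0$. Differentiating the equation and testing by $\zeta^2\partial_iU$ gives
\begin{equation}\label{boch}
\sum_iQ_U(\zeta\partial_iU)=\int_\Omega\big(|\nabla\zeta|^2|\nabla U|^2+\zeta^2\nabla g\cdot\nabla U\big)-\int_\Gamma\zeta^2\,\mathrm{II}(\nabla U,\nabla U),
\end{equation}
where $\mathrm{II}$ is the second fundamental form of $\Gamma$. Expanding the squares gives
\begin{equation}\label{sz}
Q_U(\zeta|\nabla U|)=\sum_iQ_U(\zeta\partial_iU)-\int_\Omega\zeta^2\A(U)^2.
\end{equation}

We may assume that $\ell$ is large, since otherwise there is nothing to prove. We use the interior configuration with $\gamma=1$. The definition of $\ell$ gives $\tau^9/T+\tau/L\le C/\ell$, and in particular $\tau\le T\le\sigma^{-2}$.

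Call $(x_0,t_0)\in\Omega\times(0,T)$ \emph{quiet} if $t_0\ge1$, $K_3\subset\Omega$, $Rb(t_0)\le1$ and \eqref{quiet} holds. By \eqref{est3} and Chebyshev's inequality, the points that are not quiet fill a fraction at most
\[
\frac{CR}L+\frac{CR^d}T\Big(R^2+\frac{\tau^2}{\rho^2}\Big)\le C\Big(\frac\tau L+\frac{\tau^9}T\Big)\le\frac C\ell
\]
of $\Omega\times(0,T)$. Suppose that a point is quiet and $U=u(t_0)$ is not $\ell$-stable at $x_0$. Then $F''(U)<0$ somewhere in $B_\ell(x_0)$, so \eqref{bounds} holds by Lemma~\ref{lem:snap}, and $S(t_0)$ occurs. By Proposition~\ref{prop:esc}, the expected fraction of such points is at most $\sigma^2\le C/\ell$. This bounds the first term in the theorem.

Now take a quiet point at which $U$ is $\ell$-stable. Let $\zeta_0$ be a standard cutoff of $B_{\ell/2}(x_0)$ in $B_\ell(x_0)$, and let $\bar x$ be the barycentre of $\zeta_0|\nabla U|\,dx$ (or $x_0$, if this measure vanishes). For $\zeta=\zeta_0\,(x_i-\bar x_i)$, the function $\zeta|\nabla U|$ has zero mean. With $g=\mu+f$ we have
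\[
\ell^4\int_{B_\ell(x_0)}|\nabla g|^2\le C\ell^4(R^{-2}+\sigma^2\ell^d)\le C\ell^d.
\]
So stability and \eqref{boch}--\eqref{sz} give
\[
\int_{B_{\ell/2}(x_0)}|x-\bar x|^2\A(U)^2\le C\int_{B_\ell(x_0)}(1+|\nabla U|^2).
\]
The ball $|x-\bar x|\le\sqrt\ell$ has volume at most $C\ell^{d-1}$. Therefore
\[
\int_{B_{\ell/2}(x_0)}\min\{1,\A(U)^2\}\le\frac C\ell\int_{B_\ell(x_0)}(1+|\nabla U|^2).
\]
At all other points we bound the integrand on the left by $1$. Averaging over $(x_0,t_0)$ and using \eqref{est1} completes the proof.\qed

\subsection{Instability of approximate equilibria}

\begin{prop}\label{prop:stat}
Let $\Omega_1$ be uniformly convex and $|m|<r_s$. There are $\gamma\in(0,1]$, $C_0\ge1$ and $L_0$, depending also on $m$, with the following property. Let $L\ge L_0$. Let $U\in H^3(\Omega)$ have mean $m$, satisfy \eqref{bounds} on $\Omega$, and solve
\[
-\Delta U+F'(U)=\bar\mu+g,\qquad\partial_\nu U=0,
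\]
where $\bar\mu\in[-C_1,C_1]$ and $\|g\|_{L^\infty}+\|\nabla g\|\le L^{-4}$. If $\E(U)\ge C_0L^{d-1}$, then $Q_U(v)<-\gamma L^{-2}\|v\|^2$ for some $v\in H^1(\Omega)$ with zero mean.
\end{prop}

\begin{proof}
Write $Q=Q_U$ and $\widetilde Q(v)=Q(v)+\gamma L^{-2}\|v\|^2$. Suppose that $\widetilde Q\ge0$ on functions with zero mean. The constants below do not depend on $\gamma$ or $C_0$, and $L$ is large. Set
\[
G(r)=F(r)-\bar\mu r,\qquad Z=G'(U)=\Delta U+g,\qquad W=1+\|\nabla U\|^2.
\]
Call a ball \emph{stable} if $\widetilde Q(v)\ge0$ for all $v\in H^1(\Omega)$ vanishing outside it, whatever their mean. Of two disjoint balls at least one is stable. Otherwise a combination of two negative directions with disjoint supports would be negative and have zero mean.

\smallskip
\noindent{\bf Step 1: two consequences of stability.}
Let $\bar x\in\Omega$ be the barycentre of $|\nabla U|\,dx$, or any point of $\Omega$ if $U$ is constant. Taking $\zeta=x_i-\bar x_i$ in \eqref{boch}--\eqref{sz} and using $\mathrm{II}\ge0$, we get
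\begin{equation}\label{curv}
\int_\Omega|x-\bar x|^2\A(U)^2\le CW.
\end{equation}

Fix compact intervals $J\subset\operatorname{Int}J'$ and $J'\subset(-r_s,r_s)$, such that $\operatorname{Int}J$ contains $m$ and the zero of $F'$ in $(-r_s,r_s)$. Since $F''\le-c$ on $J'$, there is $R_0\ge1$ such that a ball $B_{R_0}(x)$, $x\in\Omega$, on which $U\in J'$ is not stable. To see this, test with $(R_0-|\cdot-x|)_+$. The centres of such balls thus lie in a set of diameter at most $2R_0$.

Consider any other $x$ with $U(x)\in J$. On $B_{R_0}(x)$ the function $U$ takes all values in one component of $J'\setminus J$, where $F'$ is strictly monotone. So $|Z|\ge c$ at some point of this ball. As $|\nabla Z|\le C$, we get $\int_{B_{2R_0}(x)}Z^2\ge c$. Let $A^+$ denote the $2R_0$-neighbourhood of a measurable set $A\subset\Omega$. Integrating in $x$, we obtain the first of the inequalities
\begin{equation}\label{loc}
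|A\cap\{U\in J\}|\le C+C\int_{A^+}Z^2,\qquad\int_AZ^2\le C+C\int_{A^+}|\nabla U|^2.
\end{equation}
The second follows by testing $Z=\Delta U+g$ with $\zeta^2Z$, where $\zeta=(1-\operatorname{dist}(\cdot,A))_+$. In particular, $\|Z\|_{H^1}^2\le CW$.

\smallskip
\noindent{\bf Step 2: distribution of the energy.}
We claim that there are constants $c_2,\eps_2>0$ such that, for all $y\in\Omega$,
\begin{equation}\label{distr}
\E(U)\le CW,\qquad\|Z\|^2\ge c_2W,\qquad\int_{\Omega\setminus B_{\eps_2L}(y)}|\nabla U|^2\ge c_2W.
\end{equation}
Let $\eps_1>0$ be a small constant, fixed below. If $W\ge\eps_1L^d$, the first and third bounds follow from \eqref{bounds}, with $\eps_2$ small. The second follows from
\[
\|\nabla U\|^2=-\int_\Omega(U-m)(Z-g)\le CL^{d/2}(\|Z\|+1).
\]

Assume now $W\le\eps_1L^d$. We first show that
\begin{equation}\label{mu}
|\bar\mu|\le CWL^{-d}.
\end{equation}
The function $P=\frac12|\nabla U|^2-G(U)$ has gradient $D^2U\nabla U-(\Delta U+g)\nabla U$. Hence $|\nabla P|\le C(\A(U)+|g|)|\nabla U|$, and \eqref{curv} gives $\int|x-\bar x||\nabla P|\le CW$. By \eqref{loc}, $|\{U\in J\}|\le C\eps_1L^d$. Since $U$ is bounded and has mean $m$, the sets $A_-=\{U<\min J\}$ and $A_+=\{U>\max J\}$ both have measure at least $cL^d$.

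The pairs $(x_-,x_+)\in\Omega^2$ whose segment meets $B_{\eps L}(\bar x)$ have measure at most $C\eps L^{2d}$. For a fixed small $\eps$, the remaining pairs in $A_-\times A_+$ have measure at least $cL^{2d}$. By convexity of $\Omega$, the integral of $|P(x_+)-P(x_-)|$ over them is at most
\[
CL^{d+1}\int_{\Omega\setminus B_{\eps L}(\bar x)}|\nabla P|\le CL^dW.
\]
Also $\int(|\nabla U|^2+Z^2)\le CW$. So for one such pair the values $p_\pm=U(x_\pm)$ satisfy
\begin{equation}\label{bit}
G'(p_-)^2+G'(p_+)^2+|G(p_+)-G(p_-)|\le CWL^{-d},\qquad p_+-p_-\ge|J|.
\end{equation}
By {\bf A1}, the only bitangent of the graph of $F$ is the horizontal axis. By compactness, \eqref{bit} therefore forces $\bar\mu$ to be small when $\eps_1$ is small. Moreover,
\begin{equation}\label{FF}
F(r)\le CF'(r)^2\le C\big(G'(r)^2+\bar\mu^2\big)\qquad\text{for }|r|\le r_1,\ r\notin J.
\end{equation}
Thus $|\bar\mu||J|\le|G(p_+)-G(p_-)|+F(p_+)+F(p_-)\le C(WL^{-d}+\bar\mu^2)$, and \eqref{mu} follows.

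From \eqref{loc}, \eqref{mu} and \eqref{FF} we get
\begin{equation}\label{FZ}
\int_AF(U)\le C\int_{A^+}Z^2+C\eps_1W+C.
\end{equation}
This proves $\E(U)\le CW$; in particular $W$ is large. Next,
\[
\int_\Omega F''(U)|\nabla U|^2=-\int_\Omega Z(Z-g)\le1.
\]
We have $F''\ge c$ near $\pm r_*$, while $F\ge c$ elsewhere, and $|\nabla U|\le C_1$. It follows that
\begin{equation}\label{WF}
W\le C\int_\Omega F(U)+C.
\end{equation}
Together with \eqref{FZ}, this gives the second bound in \eqref{distr} for $\eps_1$ small.

For the third bound, let $e=\frac12|\nabla U|^2+F(U)$. We use the Pohozaev identity
\[
\int_\Omega\big(e\dive X-DX\nabla U\cdot\nabla U\big)=\int_\Gamma e\,X\cdot\nu-\int_\Omega(\bar\mu+g)\,X\cdot\nabla U.
\]
If $|X|\le CL$, an integration by parts and \eqref{mu} bound the last integral by
\[
CWL^{-d}\big(L^{d-1}\|X\|_{L^\infty}+\|\dive X\|_{L^1}\big)+C.
\]
The choice $X=x$ gives $\int_\Gamma e\le CW/L$, because $x\cdot\nu\ge cL$. Now let $r=\eps_2L$ and $X=(x-y)\zeta$, with $\zeta$ a standard cutoff of $B_{2r}(y)$ in $B_{4r}(y)$. On $B_{2r}(y)$ the integrand on the left is at least $dF(U)$. Hence
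\[
\int_\Omega F(U)\le C\int_{\Omega\setminus B_{2r}(y)}e+C\eps_2W+C.
\]
By \eqref{WF}, \eqref{FZ} and \eqref{loc},
\[
W\le C\int_{\Omega\setminus B_r(y)}|\nabla U|^2+C(\eps_1+\eps_2)W+C.
\]
Choosing first $\eps_1$ and then $\eps_2$ small proves \eqref{distr}.

\smallskip
\noindent{\bf Step 3: a cheap way to adjust the mass.}
Cover $\Omega$ by a bounded number of balls of radius $r=\eps_2L/10$ with centres in $\Omega$. By \eqref{distr}, two of them have centres at distance at least $9r$ and each carry at least $cW$ of the integral of $|\nabla U|^2$. For one of these centres $y$, the ball $B_{3r}(y)$ is stable. Let $\zeta_1$ be a standard cutoff of $B_r(y)$ in $B_{2r}(y)$, and $\zeta_2$ one of $B_{2r}(y)$ in $B_{3r}(y)$. By \eqref{bounds}, \eqref{boch} and \eqref{sz}, the function $z=\zeta_1|\nabla U|$ satisfies
\begin{equation}\label{carrier}
\int_\Omega z\ge cW,\qquad\widetilde Q(z)\le CL^{-2}W.
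\end{equation}
Let $w\in H^1(\Omega)$ and $s=\int w/\int z$. For the associated bilinear form we have $\widetilde Q(w,z)=\widetilde Q(\zeta_2w,z)$. The Schwarz inequality in the stable ball gives
\begin{equation}\label{key}
0\le\widetilde Q(w-sz)\le\widetilde Q(w)+2|s|\,\widetilde Q(\zeta_2w)^{1/2}\widetilde Q(z)^{1/2}+s^2\widetilde Q(z).
\end{equation}

\noindent{\bf Step 4: negative directions.}
Let $\theta,\eps\in(0,1)$ be small and $\kappa=\eps/L$. Consider the inverse stereographic projection $\Phi:\R^d\to S^d$ and its conformal factor $\omega$:
\[
\Phi=\frac{(2\kappa x,\ 1-\kappa^2|x|^2)}{1+\kappa^2|x|^2},\qquad\omega=\frac{2\kappa}{1+\kappa^2|x|^2},\qquad\alpha=\nabla\log\omega.
\]
On $\Omega$ we have $\omega=2\kappa(1+O(\eps^2))$, $|\alpha|\le C\eps\kappa$ and $D\alpha=-2\kappa^2(I+O(\eps^2))$. The vectors $\Theta_i=\partial_i\Phi/\omega$ and $\Phi$ form an orthonormal basis of $\R^{d+1}$, and
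\[
\partial_j\Theta_i=\alpha_i\Theta_j-\delta_{ij}\Big(\sum_l\alpha_l\Theta_l+\omega\Phi\Big).
\]
Define $w=(w_1,\dots,w_{d+1})=\sum_i\partial_iU\,\Theta_i+h\Phi$, with $h=-\theta\kappa Z$. Then
\[
|w|^2=|\nabla U|^2+h^2,\qquad|\nabla w|^2=|D^2U+N|^2+|\nabla h-\omega\nabla U|^2,
\]
where $N=(\alpha\cdot\nabla U+\omega h)I-\alpha\otimes\nabla U$. Consequently, for $\zeta=1$ or $\zeta=\zeta_2$,
\begin{align}
\sum_aQ(\zeta w_a)={}&\sum_iQ(\zeta\partial_iU)+Q(\zeta h)\notag\\
&+\int_\Omega\zeta^2\Big(2\alpha\cdot\dive\big(\nabla U\otimes\nabla U-|\nabla U|^2I\big)+\omega^2|\nabla U|^2+|N|^2\Big)\notag\\
&+2\int_\Omega\zeta^2\omega\,(h\Delta U-\nabla h\cdot\nabla U).\label{frame}
\end{align}
We integrate the divergence by parts. The boundary term $-2\int_\Gamma\zeta^2\alpha\cdot\nu\,|\nabla U|^2$ is at most $C\eps^2L^{-1}\int_\Gamma\zeta^2|\nabla U|^2$. Since $\mathrm{II}\ge c/L$, it is absorbed by the boundary term of \eqref{boch} when $\eps$ is small. For $\zeta=\zeta_2$ all the remaining terms are at most $CL^{-2}W$. As $\|w\|^2\le CW$, we obtain
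\begin{equation}\label{cut}
\sum_a\widetilde Q(\zeta_2w_a)\le CL^{-2}W.
\end{equation}

For $\zeta=1$, leaving out the two boundary terms, the three lines of \eqref{frame} are bounded as follows. The first is at most $L^{-4}\sqrt W+C\theta^2\kappa^2W$. The second equals
\[
\int_\Omega\big((2\dive\alpha+\omega^2)|\nabla U|^2-2D\alpha\nabla U\cdot\nabla U+|N|^2\big)\le-4(d-2)\kappa^2\|\nabla U\|^2+C\eps^2\kappa^2W.
\]
The third equals
\[
\int_\Omega\big(4\omega h(Z-g)+2h\nabla\omega\cdot\nabla U\big)\le-4\theta\kappa^2\|Z\|^2+C\kappa^2\sqrt W+C\kappa^3W.
\]
Recall that $\|Z\|^2\ge c_2W$ and $W\ge cL^{d-1}$. Choosing first $\theta$ small, then $\eps$ small and then $L$ large, we find $c_3>0$ such that
\begin{equation}\label{neg}
\sum_aQ(w_a)\le-c_3L^{-2}W.
\end{equation}

\noindent{\bf Step 5: conclusion.}
Since $U$ and $Z$ are bounded, an integration by parts gives $|\int_\Omega w|\le CL^{d-1}$. By \eqref{carrier} and \eqref{distr}, the numbers $s_a=\int w_a/\int z$ satisfy $|s_a|\le CL^{d-1}/W\le C/C_0$. We sum \eqref{key} over the components $w_a$ and use \eqref{carrier}, \eqref{cut} and \eqref{neg}:
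\[
0\le L^{-2}W\big(-c_3+C\gamma+C/C_0\big).
\]
This is a contradiction if $\gamma$ is small and $C_0$ is large.
\end{proof}

\subsection{Complete phase separation}
Here we prove Theorem~\ref{thm:poly}. Take $\gamma$ and $C_0$ from Proposition~\ref{prop:stat}, and $\tau,\rho$ from \eqref{par} in the global configuration. Let $T_*=C_2L^d\tau^4$, with $C_2$ to be chosen. This is a constant multiple of $L^{d+16}|\log\sigma|^4$. Since $\sigma\le L^{-11}$, we have $\tau\le T_*\le1/(\sigma^2L)$ for $L$ large.

Call $t_0\in(0,T_*)$ \emph{quiet} if $t_0\ge1$, $b(t_0)\le L^{-6}$ and \eqref{quiet} holds. By \eqref{est3}, the other times have measure at most
\[
CL^d\big(L^{12}+\tau^2/\rho^2\big)\le CL^d\tau^4.
\]
For $C_2$ large, the quiet times thus have measure at least $T_*/2$ in every realization.

At almost every quiet time, let $\bar\mu$ be the mean of $\mu+f$ and put $g=\mu+f-\bar\mu$. By \eqref{osc},
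\[
\|g\|_{L^\infty}+\|\nabla g\|\le CL^{-5}+C\sigma L^{d/2}\le L^{-4}.
\]
By Lemma~\ref{lem:snap} and Proposition~\ref{prop:stat}, either $\E(u(t_0))<C_0L^{d-1}$ or $S(t_0)$ occurs.

By Proposition~\ref{prop:esc}, the set of $t_0\in(1,T_*)$ for which $S(t_0)$ occurs has expected measure at most $\sigma^2T_*$. So, with probability at least $1-2\sigma^2\ge1-\sigma$, its measure is less than $T_*/2$. In that case $\E(u(t_0))<C_0L^{d-1}$ for some $t_0<T_*$. For $T_*\le t\le1/(\sigma^2L)$, inequality \eqref{energy} then gives
\[
\E(u(t))\le C_0L^{d-1}+C\sigma^2L^dt\le CL^{d-1},
\]
which proves the theorem.\qed

\appendix
\section{Appendix}

\begin{lem}\label{lem:ehr}
For every $\eps>0$ there is $C_\eps$, independent of $L$, such that
\[
\|w\|_H^2\le\eps\|w\|_{H^1(\Omega)}^2+C_\eps\|w\|_*^2\qquad\text{for all }w\in H^1(\Omega)\text{ with }(w,1)_H=0.
\]
\end{lem}

\begin{proof}
Extend $w$ to $H^1(\R^d)$, and let $v$ be its mollification at scale $r\le1$. The trace inequality $\|z\|_{L^2(\Gamma)}^2\le C\|z\|\|z\|_{H^1}$ gives $\|w-v\|_H\le C\sqrt r\,\|w\|_{H^1}$ and $a(v,v)\le C_r\|w\|_{H^1}^2$. Hence
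\[
\|w\|_H^2=(w,w-v)_H+(w,v)_H\le C\sqrt r\,\|w\|_{H^1}^2+C_r\|w\|_*\|w\|_{H^1},
\]
and Young's inequality concludes the proof.
\end{proof}

\begin{lem}\label{lem:cone}
Let $R\ge2$ and $|V|\le C$. Let $z\in L^2(0,\tau;H^2(B_R(y)))$ solve $\partial_tz+\Delta^2z=\Delta(Vz)$ with $z(0)=0$. Then
\[
\|z(\tau)\|_{L^2(B_1(y))}^2\le Ce^{C\tau-R}\int_0^\tau\!\!\int_{B_R(y)}z^2.
\]
\end{lem}

\begin{proof}
Let $\varphi=\exp(-\sqrt{1+|x-y|^2})$, and let $\zeta$ be a cutoff of $B_{R-1}(y)$ in $B_R(y)$. Testing by $\zeta^4\varphi z$ and using Young's inequality, we get
\[
\frac d{dt}\int\zeta^4\varphi z^2+\int\zeta^4\varphi|\Delta z|^2\le C\int\zeta^2\varphi|\nabla z|^2+C\int_{B_R(y)}\varphi z^2.
\]
An integration by parts bounds $\int\zeta^2\varphi|\nabla z|^2$ by $\eps\int\zeta^4\varphi|\Delta z|^2+C_\eps\int_{B_R(y)}\varphi z^2$. Since $\varphi\le\zeta^4\varphi+Ce^{-R}$, the Gronwall lemma gives the claim.
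\end{proof}

For the last lemma, let $\K$ be either $\Omega$, with Neumann conditions, or a cubic torus of side at least $1$. On functions with zero mean, put $\|w\|_{-1}=\|\nabla(-\Delta)^{-1}w\|$. Given $V_0$ with $|V_0|\le C$, let $Q(w)=\int_\K(|\nabla w|^2+V_0w^2)$. Since $\|w\|^2\le\|\nabla w\|\|w\|_{-1}$,
\begin{equation}\label{gard}
\|w\|_{H^1}^2\le2Q(w)+C\|w\|_{-1}^2.
\end{equation}
So there is a basis $\{\phi_i\}$, orthonormal for $\|\cdot\|_{-1}$, with $Q(\phi_i,\cdot)=-\lambda_i(\phi_i,\cdot)_{-1}$ and $C\ge\lambda_1\ge\lambda_2\ge\cdots$. Given $\lambda\in(0,1]$, let $\Pi$ be the orthogonal projection on the span of the $\phi_i$ with $\lambda_i\ge\lambda$, and set
\[
[\psi]^2=\sum_{\lambda_i\ge\lambda}\Big(\int_\K\psi\phi_i\Big)^2=\|\Pi\Delta\psi\|_{-1}^2.
\]
Then $[\psi]\le\|\nabla\psi\|$. Also $[\psi]\le C\|\psi\|$, by \eqref{gard} and because $Q\le0$ on the range of $\Pi$. No spectral gap is needed in what follows.

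\begin{lem}\label{lem:grow}
There is $c>0$ with the following property. Let $\lambda\tau\ge1$, $\|\nabla\psi\|\le1$, $[\psi]>0$ and $|V|\le C$. Suppose that $\|V(t)-V_0\|\le\eps$ for $t\in(0,\tau)$, where $\eps\tau\le c[\psi]^2$. Then the solution of \eqref{lin} on $\K$ satisfies $\|w(\tau)\|_{-1}^2\ge c[\psi]^2e^{\lambda\tau}$.
\end{lem}

\begin{proof}
For $v$ with zero mean,
\[
(\partial_tw,v)_{-1}+Q(w,v)=\vartheta\int_\K\psi v-\int_\K(V-V_0)wv,
\]
and the last integral is bounded by $C\eps\|w\|_{H^1}\|v\|_{H^1}$. Let $w^0$ be the solution for $V=V_0$. Duhamel's formula and $\vartheta\ge0$ give $\|\Pi w^0(1)\|_{-1}\ge[\psi]$. Energy estimates on $(0,1)$, based on \eqref{gard}, give $\|w(1)\|_{-1}\le C$ and $\|(w-w^0)(1)\|_{-1}\le C\eps$. Put
\[
p=\|\Pi w\|_{-1}^2,\qquad q=\|w-\Pi w\|_{-1}^2,\qquad D=Q(w-\Pi w)+\lambda q\ge0.
\]
Then $p(1)\ge[\psi]^2/4$ and $q(1)\le\Lambda p(1)$, with $\Lambda=C/[\psi]^2\ge1$.

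By \eqref{gard}, $\|\Pi w\|_{H^1}^2+\|w-\Pi w\|_{H^1}^2\le C(p+q+D)$. For $t>1$ we therefore have
\[
\tfrac12p'\ge\lambda p-C\eps(p+q+D),\qquad\tfrac12q'\le\lambda q-D+C\eps(p+q+D).
\]
If $c$ is small, so is $\eps\Lambda\tau$. As long as $p>0$ and $q\le2\Lambda p$, the terms containing $\eps D$ can be absorbed, and we find
\[
\Big(\frac qp\Big)'\le C\eps\Lambda^2,\qquad y'\ge(2\lambda-C\eps\Lambda)y\ge\lambda y,\qquad\text{where }y=p-\frac q{4\Lambda}\in\Big[\frac p2,p\Big].
\]
The first inequality keeps $q/p\le3\Lambda/2$ up to time $\tau$, and the second keeps $p>0$. So both hold on $[1,\tau]$, and $p(\tau)\ge y(1)e^{\lambda(\tau-1)}\ge c[\psi]^2e^{\lambda\tau}$.
\end{proof}

\end{document}
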